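\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\HH}{\mathcal H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sa}{\mathsf a}
\newcommand{\sD}{\mathsf D}
\newcommand{\sH}{\mathsf H}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}

\begin{document}

\title{Crossing geodesics and large sup-norms of eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Near any compact hyperbolic surface, a Baire generic metric of class $C^{2,\alpha}$ has $L^2$-normalized eigenfunctions whose sup-norms exceed $\la^\alpha$ along a sequence of frequencies $\la$, provided $\alpha>0$ is small. These metrics are negatively curved, so Sarnak's conjectured bound $O(\la^\e)$ is false in the class $C^{2,\alpha}$. In dimension $n\ge3$, generic $C^k$ metrics, $2\le k<n$, have eigenfunctions of size $\la^{\frac{n-k}2-\e}$. The proof for surfaces uses potentials built from beams that cross at small angles, a martingale of resolvents, and an entropy inequality.
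\end{abstract}

\maketitle

\section{Introduction and main results}

Throughout, $(M,g)$ is a compact Riemannian manifold without boundary, of dimension $n\ge2$, and $e_\la$ is a real function with
\[
(\Delta_g+\la^2)e_\la=0,\qquad \|e_\la\|_{L^2(M)}=1 .
\]
The bound $\|e_\la\|_\infty=O(\la^{\frac{n-1}2})$ holds for all smooth metrics \cite{Ho}, and even for $C^{1,1}$ metrics \cite{Sm}. Sogge and Zelditch \cite{SZ1,SZ2}, and Sogge, Toth and Zelditch \cite{STZ}, tied its saturation to the refocusing of geodesics. For real analytic $g$, by \cite{SZ2}, the spectral projectors onto shrinking windows saturate it exactly when there is a self-focal point whose first return map preserves a finite absolutely continuous measure.

One would like to know how large eigenfunctions can be when geodesics do not refocus at all. The test case is negative curvature. There B\'erard \cite{Be} gained a factor $\sqrt{\log\la}$ (see \cite{CG} for extensions), and for negatively curved surfaces Sarnak \cite{Sa} conjectured that
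\begin{equation}\label{sarnak}
\|e_\la\|_{L^\infty(M)}=O(\la^\e)\quad\text{for every }\e>0 .
\end{equation}
Power savings over B\'erard's bound are known for arithmetic surfaces \cite{IS} and for $\la$-dependent random perturbations of the operator \cite{IV}. The lower bounds known to us in negative curvature are arithmetic. They are powers of $\la$ in certain dimensions $n\ge3$ \cite{RS,Do}, but on surfaces they are only $\la^{o(1)}$ \cite{IS,Mi}.

We shall show that \eqref{sarnak} fails, and does so typically, for metrics with a little more than two derivatives. Let $\mathcal M^{2,\alpha}$ be the closure of the smooth metrics in the space of $C^{2,\alpha}$ metrics on $M$.

\begin{theorem}\label{main}
Let $(M,g_0)$ be a compact surface of curvature $-1$. There are $\alpha>0$ and a $C^2$-neighborhood $\mathcal U$ of $g_0$, consisting of negatively curved metrics, with the following property. For a residual set of $g\in\mathcal U\cap\mathcal M^{2,\alpha}$, every orthonormal basis of eigenfunctions satisfies
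\[
\limsup_{\la\to\infty}\ \la^{-\alpha}\|e_\la\|_{L^\infty(M)}=\infty .
\]
\end{theorem}

The geodesic flows of these metrics are Anosov, and they have no conjugate points. Thus polynomial growth on a surface requires neither focusing nor arithmetic. The easier half of the proof gives an explicit exponent in higher dimensions.

\begin{theorem}\label{high}
Let $2\le k<n$ be integers. For a residual set of $C^k$ metrics on $M$, every orthonormal basis of eigenfunctions satisfies $\limsup\la^{-\gamma}\|e_\la\|_\infty=\infty$ for all $\gamma<\frac{n-k}2$.
\end{theorem}

Since negative curvature is an open condition in $C^k$, Theorem~\ref{high} applies to a residual set of negatively curved metrics as well.

\subsection{Spectral clusters and eigenfunctions}

Let $g$ be smooth. Fix a real $\chi\in C_0^\infty((\frac12,2))$ equal to one near $1$, and put $\phi_x=\chi(-\la^{-2}\Delta)\delta_x$. For a smooth real potential $V$ let
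\[
\mm_x(V,\eta)=\sup_{|I|=\eta}\|1_I(-\Delta+V)\phi_x\|_2^2 ,
\]
the supremum being over closed intervals. This is the largest spectral mass at $x$ in a window of length $\eta$. Note that windows are measured in the eigenvalue $\la^2$, not in the frequency $\la$. Our first proposition turns a cluster into a single eigenfunction.

\begin{proposition}\label{cluster}
Fix an integer $k$. Let $\la$ be large, $0<\eta\le1$ and $\|V_0\|_\infty\le\eta\la^{1/2}$. Then there is a smooth $V$ with $\|V-V_0\|_{C^j}\le C\eta\la^j$ for $0\le j\le k$, such that $-\Delta+V$ has a simple eigenvalue $E\in[\la^2/5,4\la^2]$ whose normalized eigenfunction satisfies
\[
\|u\|_\infty^2\ge c\,\mm_x(V_0,\eta).
\]
The constants $c,C>0$ depend only on $g$ and $k$.
\end{proposition}

On a surface, Weyl's law predicts mass $O(1)$ in a unit window. The heart of the paper is that this prediction can be violated by a power of $\la$.

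\begin{proposition}\label{excess}
Let $g_0$ be as in Theorem~\ref{main}. There are a $C^2$-neighborhood $\mathcal U$ of $g_0$ and $\sigma\in(0,\frac12)$ such that the following holds for each smooth $g\in\mathcal U$. For arbitrarily large $\la$ there are $x\in M$ and a smooth real $V$ with
\begin{equation}\label{adm}
\|V\|_\infty\le\la^{1/4},\qquad \|V\|_{C^2}\le\la^{2-\sigma},\qquad \|V\|_{C^3}\le\la^3,
\end{equation}
and $\mm_x(V,1)\ge\la^\sigma$.
\end{proposition}

We first deduce the theorems. Given $\gamma$ and $j$, consider the metrics that have a simple eigenvalue $\la^2$ with $\la>j$ and $\|e_\la\|_\infty>j\la^\gamma$. They form a $C^2$-open set. By Baire's theorem it is enough to show that they approximate each smooth metric $g$ in question.

For Theorem~\ref{main} take $\alpha=\gamma=\sigma/5$. Let $V_0$ be given by Proposition~\ref{excess}, and let $\eta=\la^{-\sigma/2}$. Then $\mm_x(V_0,\eta)\ge\frac12\la^{\sigma/2}$, so Proposition~\ref{cluster} gives $V,E,u$ with $\|u\|_\infty\ge c\la^{\sigma/4}$. In dimension two, $(-\Delta+V)u=Eu$ says that $u$ is an eigenfunction of the metric $(1-V/E)g$ with eigenvalue $E$. We have $\|V/E\|_{C^2}\le C\la^{-\sigma/2}$ and $\|V/E\|_{C^3}\le C\la$. By interpolation $\|V/E\|_{C^{2,\alpha}}\to0$, as required.

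For Theorem~\ref{high} take $V_0=0$ and $\eta=\la^{2-k}/\log\la$. Since $\|\phi_x\|_2^2\approx\la^n$, the pigeonhole principle gives $\mm_x(0,\eta)\ge c\eta\la^{n-2}$. Hence $\|u\|_\infty^2\ge c\la^{n-k}/\log\la$. The equation
\[
-\Delta f+E\bigl(f^{\frac{n+2}{n-2}}-f\bigr)+Vf=0
\]
has the constants $1\mp C\eta\la^{-2}$ as sub- and supersolutions, and so it has a solution between them. Elliptic estimates at the scale $\la^{-1}$ give $\|f-1\|_{C^k}\le C\eta\la^{k-2}\to0$. By the conformal transformation law, $u/f$ is an eigenfunction of $f^{4/(n-2)}g$ with the simple eigenvalue $E$. This proves Theorem~\ref{high}.

\subsection{Outline of the proof of Proposition~\ref{excess}}

A potential of frequency $\la\vartheta$ may have size almost $\vartheta^{-2}$ without violating \eqref{adm}. It couples only rays that cross at an angle $\lesssim\vartheta$. In negative curvature such crossings come from geodesics that stay together for a time $L\approx2\log(1/\vartheta)$ and then separate. We code geodesic segments by words, and we use crossing pairs of words to write down potentials with a prescribed action on a spectral window.

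We then shrink the window by a factor $4$ at a time, adding at each step a random multiple of such a potential. The randomness is arranged so that the imaginary part of the resolvent is an exact martingale. At each step there are two possibilities. Either the density of states acquires a fluctuation of unit size, or observing the word of a geodesic destroys a definite amount of information about the energy. An entropy inequality shows that, for a suitable word length, the second possibility is rare. The fluctuations then multiply up to a power of $\la$.

Several of the tools have a history. Long words and entropy were brought to eigenfunctions by Anantharaman \cite{An} and Anantharaman and Nonnenmacher \cite{AN}. The conditional entropy that we use is closely related to that of Alicki and Fannes \cite{AF}. Averaging resolvents over Cauchy variables is Lloyd's device \cite{Ll}, and the identity \eqref{null} is a relative of the div-curl lemma \cite{Ta}. Bourgain \cite{Bo} produced unbounded eigenfunctions by perturbing flat tori, and there are counterparts for graphs of large girth \cite{GS}.

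\subsection{Potential further improvements}

The exponent $\alpha$ that we obtain is very small, and we have not computed it. Theorem~\ref{main} says nothing about \eqref{sarnak} for $C^\infty$ metrics, or for constant curvature. Our potentials have frequency $\la^{1-\delta}$ with $\delta$ small, and we do not know whether there are counterexamples of class $C^k$ for every finite $k$.

\subsection{Organization}

Proposition~\ref{cluster} is proved in \S2. In \S3 we construct the potentials carried by crossing geodesics, and in \S4 we use them to prove Proposition~\ref{excess}.

\section{From spectral clusters to eigenfunctions}

Write $\phi=\phi_x$ and $\mm=\mm_x$. The following lemma narrows a window at a small cost in mass.

\begin{lemma}\label{narrow}
Let $\delta$ be a small negative power of $2$, and let $\|V\|_\infty\le\la$ and $\eta\delta^{-14}\le\la$. Suppose that $\mm(V,\eta)$ is attained on an interval $I\subset[0,4\la^2]$. Then there is a smooth $W$ with
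\[
\|W\|_{C^j}\le C_j\eta\,\delta^{-14-17j}\la^j,\qquad \mm(V+W,\delta\eta)\ge(1-C\delta)\,\mm(V,\eta).
\]
\end{lemma}

\begin{proof}
Let $H=-\Delta+V$ and $m=\mm(V,\eta)$, and let $E$ be the center of $I$. Split $I$ into $\delta^{-3}$ equal intervals $I_k$ with centers $E+t_k$, and let $\psi_k=1_{I_k}(H)\phi$. With $\xi_k$ independent and uniform on $[-1,1]$, put
\[
\psi=\sum(1+\delta\xi_k)\psi_k,\qquad f=\sum t_k(1+\delta\xi_k)\psi_k,\qquad r=\Bigl(\sum\psi_k^2\Bigr)^{1/2}.
\]
Then $\|\psi\|_2\le(1+\delta)\sqrt m$ and $\langle\psi,\phi\rangle\ge(1-\delta)m$. Also $\|(H-E)\psi-f\|_2\le\delta^3\eta\sqrt m$, and $|f|\le\eta\delta^{-3/2}r$ pointwise.

At each point $y$, some $|\psi_k(y)|$ is at least $\delta^{3/2}r(y)$. So if $r(y)>0$, the probability that $|\psi(y)|\le\delta^{12}r(y)$ is at most $\delta^{19/2}$. Let $W_0=-f/\psi$ where $|\psi|>\delta^{12}r$, and $W_0=0$ elsewhere. Then $\|W_0\|_\infty\le\eta\delta^{-14}$ and $\E\|f+W_0\psi\|_2^2\le\delta^6\eta^2m$. We may therefore fix the $\xi_k$ so that
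\[
\|(H+W_0-E)\psi\|_2\le2\delta^3\eta\sqrt m .
\]

Let $W=e^{t\Delta}W_0$ with $\sqrt t=\delta^{17}/\la$. It has the stated derivative bounds. Let $w=(H+W-E-i\delta^2\eta)^{-1}\phi$. Since $\phi$ has frequencies $O(\la)$, pairing the equation for $w$ with $\phi$ gives $\|\phi\|_2\le C\la^2\|w\|_2$. Pairing it with $w$ then gives $\|\nabla w\|_2\le C\la\|w\|_2$. Likewise $\|\nabla\psi\|_2\le C\la\|\psi\|_2$. As $\|(1-e^{t\Delta})F\|_1\le C\sqrt t\,\|\nabla F\|_1$, we get
\[
\Bigl|\int(W-W_0)w\psi\Bigr|\le C\delta^3\eta\|w\|_2\|\psi\|_2 .
\]
Consequently
\[
(1-\delta)m\le\Bigl|\int w\,(H+W-E-i\delta^2\eta)\psi\Bigr|\le(1+C\delta)\,\delta^2\eta\|w\|_2\sqrt m .
\]
On the other hand, cover the line by intervals of length $\delta\eta$, one of them centered at $E$. The spectral theorem gives $(\delta^2\eta\|w\|_2)^2\le(1+C\delta^2)\,\mm(V+W,\delta\eta)$, and the lemma follows.
\end{proof}

To prove Proposition~\ref{cluster}, suppose that $\|V\|_\infty\le C\eta\la^{1/2}$. Since $\phi$ has $(-\Delta)$-spectrum in $[\la^2/2,2\la^2]$, its spectral mass for $-\Delta+V$ outside $[\la^2/4,3\la^2]$ is at most $C\la^{-4}\|V\|_\infty^2\|\phi\|_2^2\le C\eta\la^{-3}\|\phi\|_2^2$. In particular $m_0=\mm(V_0,\eta)\ge c\eta\la^{-2}\|\phi\|_2^2$. Moreover every interval of mass at least $m_0/2$ meets $[\la^2/4,3\la^2]$.

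We can thus apply the lemma repeatedly, with $\delta_i=2^{-i}\delta_0$, $\eta_0=\eta$ and $\eta_{i+1}=\delta_i\eta_i$. Here $\delta_0$ is fixed so that $\prod(1-C\delta_i)\ge\frac12$. Since $\sum\eta_i\delta_i^{-14-17j}\le C_j\eta$, the potentials converge in $C^\infty$ to some $V$ with the required bounds. The spectral measures of $\phi$ converge weakly. Hence the limit has an atom of mass at least $m_0/2$ at some $E\in[\la^2/4,3\la^2]$. So there is a normalized eigenfunction $u$ with
\[
\sqrt{m_0/2}\le|\langle u,\phi\rangle|=|\chi(-\la^{-2}\Delta)u(x)|\le C\|u\|_\infty ,
\]
because smooth spectral cutoffs are uniformly bounded on $L^\infty$.

It remains to make the eigenvalue simple. Let $Z$ be the kernel of the projector onto the eigenspace, and choose $y$ with $Z(y,y)\ge\|u\|_\infty^2$. Add to $V$ an arbitrarily small multiple of a bump function approximating $\delta_y$. Its compression to the eigenspace is nearly of rank one. By first order perturbation theory, a simple eigenvalue splits off, with eigenfunction uniformly close to $Z(\cdot,y)/\sqrt{Z(y,y)}$. This completes the proof.

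\section{Potentials carried by crossing geodesics}

From now on $M=\Gamma\backslash\widetilde M$ is a surface, and the letter $n$ denotes the length of a word. Let $\e\le1/200$ be a small absolute constant, to be fixed in \S4. We take $\mathcal U$ so small that its metrics are close to $g_0$ and have curvature in $[-(1+\e)^2,-(1-\e)^2]$. In expressions of the form $C\e L$, the constant $C$ is always absolute. The geodesic flow is $\Phi_t$, its generator is $\mathcal X$, and $\pi$ is the projection to the base.

\subsection{Words and crossing pairs}

Fix a locally finite $\Gamma$-invariant set $\mathcal Z\subset\widetilde M$ and a smooth equivariant partition of unity $\{\chi_z\}_{z\in\mathcal Z}$, with $\chi_z$ supported in $B(z,1)$ for all $g\in\mathcal U$. Let $\ell$ be large. A unit speed geodesic $\gamma$ \emph{follows} $(z_0,\dots,z_n)$ if $d(\gamma(k\ell),z_k)\le1$ for all $k$. A \emph{word} of length $n$ is the $\Gamma$-orbit of a sequence that is followed by some geodesic. It is determined by its $n$ \emph{letters}, the orbits of the pairs $(z_k,z_{k+1})$. If $\ell$ is large enough, uniformly for $g\in\mathcal U$, then there are at most $\sa=e^{(1+2\e)\ell}$ letters, and for each geodesic $\gamma$
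\begin{equation}\label{overlap}
\#\{(z_0,\dots,z_n):\ d(\gamma(k\ell),z_k)\le2\text{ for all }k\}\le e^{\e(n+1)\ell}.
\end{equation}

\begin{lemma}\label{cross}
There is an absolute constant $C_0$ with the following property. Let $w=(z_0,\dots,z_n)$, with $L=n\ell$ large, and let $o$ be the midpoint of $z_0z_n$. Suppose that $(p,w)$, $(p',w)$, $(w,f)$, $(w,f')$ are words, and that $d(p,p')\ge C_0$ and $d(f,f')\ge C_0$. After interchanging $f$ and $f'$ if necessary, put $a=(p,w,f)$ and $a'=(p',w,f')$. Then there are closed convex strips $\Omega,\Omega'$, each bounded by two geodesics, such that:
\begin{enumerate}
\item[(i)] the geodesics following $a$ run from one end of $\Omega$ to the other, and likewise for $a'$ and $\Omega'$;
\item[(ii)] each side of $\Omega$ crosses each side of $\Omega'$, and $\Omega\cap\Omega'\subset B(o,C\e L)$.
\end{enumerate}
\end{lemma}

We call $\{a,a'\}$ a \emph{crossing pair over $w$}.

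\begin{proof}
Let $O_f\subset\partial\widetilde M$ be the arc of forward endpoints of the geodesics that meet $\bar B(z_0,1)$ and then $\bar B(f,1)$. Let $O_p$ be the arc of backward endpoints of those that meet $\bar B(p,1)$ and then $\bar B(z_n,1)$. By thinness of triangles, every geodesic from $O_p$ to $O_f$ can be parametrized to pass within an absolute distance $C_1$ of $p,z_0,z_n,f$ at the times $-\ell,0,L,L+\ell$.

The distance between two geodesics is convex. So for $C_0\gg C_1$ we have $O_f\cap O_{f'}=\emptyset=O_p\cap O_{p'}$. Seen from $o$, the sets $O_f\cup O_{f'}$ and $O_p\cup O_{p'}$ lie in small angles about opposite directions. Hence, after the interchange, $(O_p,O_f)$ and $(O_{p'},O_{f'})$ are linked. Let $\Omega$ and $\Omega'$ be the convex hulls of $O_p\cup O_f$ and $O_{p'}\cup O_{f'}$. Only the last inclusion remains to be proved.

Let a side $\gamma$ of $\Omega$ cross a side $\gamma'$ of $\Omega'$ at time $t$ and angle $\vartheta$. The convex function $d(\gamma(s),\gamma')$ is at most $2C_1$ at $s=0,L$, and it exceeds $2C_1$ at $s=-\ell,L+\ell$. So $t\in[-\ell,L+\ell]$. Let $s_-\le s_+$ be the numbers $|t|$ and $|L-t|$ in increasing order. Comparison with constant curvature gives
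\[
\vartheta e^{(1-\e)s_+}\le C,\qquad \vartheta e^{(1+\e)(s_-+\ell)}\ge c .
\]
Therefore $|t-L/2|\le C\e L$. The four vertices of the quadrilateral $\Omega\cap\Omega'$ thus lie in a ball $B(o,C\e L)$, which is convex.
\end{proof}

\subsection{Quantization of words}

Let $h=1/\la$. Let $L_*$ be a large multiple of $\ell$ with $L_*\le\beta\log\la$, where $\beta>0$ is a small absolute constant. Put $N=e^{4L_*}$. Let $\Pi$ be the spectral projector of $-\Delta$ onto $[\la^2-N,\la^2+N]$, and let $\HH$ be its range. Operators on $\HH$ are regarded as matrices in a real orthonormal basis, and $A(x,y)$ denotes the kernel of $A$. In this section we assume that
\begin{equation}\label{standing}
\Pi(x,x)\le e^{6L_*}\quad\text{for all }x .
\end{equation}

We call an error \emph{negligible} if it is $O(he^{CL_*})$, with $C$ absolute and the implied constant independent of $\la$. Only finitely many such $C$ occur. We fix $\beta$ so small that all negligible errors are at most $h^{1/2}$ for large $\la$, and $e^{2L_*}\le\la^{1/4}$.

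Let $\Op$ be a semiclassical left quantization defined by a finite atlas \cite{Zw}. It lifts to $\widetilde M$, and $\Op(b)u(x)=0$ whenever $b(x,\cdot)=0$. A function on $S^*M$ is extended to be homogeneous of degree zero and is then cut off near $|\xi|=1$. All our symbols have $C^j$ norms $O(e^{C_jL_*})$, with $C_j$ absolute. The elements of $\HH$ satisfy $(h^2\Delta+1)u=O(h^2N)$. Hence the symbol calculus and G\aa rding's inequality show that, up to negligible errors, $\hat b=\Pi\Op(b)\Pi$ has these properties:
\begin{itemize}
\item it depends only on $b|_{S^*M}$, and $\hat b=\Pi b\Pi$ if $b=b(x)$;
\item it is Hermitian and nonnegative if $b\ge0$;
\item it is unchanged when $b$ is replaced by $b\circ\Phi_t$, $|t|\le2L_*$.
\end{itemize}

For $w=(z_0,\dots,z_n)$ let $\tilde b_w=\prod_k\chi_{z_k}\circ\pi\circ\Phi_{k\ell}$, and let $b_w$ be the sum of its $\Gamma$-translates. The $b_w$ of a given length sum to one.

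Consider the words whose letters occupy the positions $-L_*/\ell\le k<L_*/\ell$. For each, take the positive part of the Hermitian part of $\hat b_w$. Conjugate these matrices by the inverse square root of their sum. This gives matrices $m_w\ge0$ with $\sum m_w=1$ exactly. For a shorter word $w$ in given positions, let $m_w$ be the sum over all its extensions. Then
\begin{equation}\label{mw}
m_w=\hat b_w+\text{negligible},
\end{equation}
whatever the positions are.

\begin{lemma}\label{frost}
Let $\rho\ge0$ have trace one, with $\rho(x,x)\le\Lambda$ for all $x$. If $w$ has length $n$, then $\tr(\rho m_w)\le C\Lambda e^{-(1-\e)n\ell/2}+\text{negligible}$.
\end{lemma}

\begin{proof}
At the time $n\ell/2$, all geodesics following $w$ lie in one tube of length $C$ and width $Ce^{-(1-\e)n\ell/2}$. So $b_w\le F\circ\pi\circ\Phi_{n\ell/2}$ for a smooth $F\ge0$ on $M$ with $\int F\le Ce^{-(1-\e)n\ell/2}$. Hence $m_w\le\Pi F\Pi$ up to a negligible error.
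\end{proof}

\subsection{The potentials}

In the next statement, $\re$ denotes the entrywise real part.

\begin{proposition}\label{pot}
Let $\rho\ge0$ be real of trace one, with $\rho(x,x)\le\Lambda$. Let $\mathcal B$ be a set of words of length $n$ in the same positions, with $L=n\ell\le L_*$ large. For each $w\in\mathcal B$ choose a crossing pair $\{a,a'\}$ over $w$ and a matrix $Y_w$ with $\|Y_w\|\le\tau^{-1}\le e^{CL_*}$. Put
\[
T_0=\sum_{w\in\mathcal B}m_a\,\rho^{1/2}Y_w\rho^{1/2}\,m_{a'} .
\]
Then there is a smooth real $V$ such that, up to negligible errors,
\begin{gather}
\Pi V\Pi=\re(T_0+T_0^{\,t}),\label{pot1}\\
h^j\|V\|_{C^j}\le\tau^{-1}\Lambda\,e^{-(j+1)L/2+C\e L},\qquad 0\le j\le3 .\label{pot2}
\end{gather}
\end{proposition}

\begin{proof}
Fix a lift of a crossing pair, with time zero at $z_0$. Let $\psi\in C_0^\infty((L/4-1,3L/4+1))$, $0\le\psi\le1$, equal one on $[L/4,3L/4]$. Let
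\[
B=\int\psi(t)\,\tilde b_a\circ\Phi_{-t}\,dt ,
\]
cut off to $\bigl||\xi|-1\bigr|\le e^{-L/2}$, and define $B'$ in the same way from $a'$. For $u_1,u_2\in\HH$, lifted to $\widetilde M$, put $v=\Op(B)u_1$ and $v'=\overline{\Op(B')u_2}$. These are compactly supported in $\Omega$ and $\Omega'$ respectively. Our building block is the function $h^2*(dv\wedge dv')$, summed over $\Gamma$.

\emph{Matrix elements.} Let $u_3,u_4\in\HH$ be real and normalized. Set
\[
\varphi_i=h*(u_i\,dv-v\,du_i),\qquad \varphi_i'=h*(u_i\,dv'-v'\,du_i).
\]
Expanding the products gives
\[
\varphi_3\wedge\varphi_4'+\varphi_4\wedge\varphi_3'=h^2\bigl(2u_3u_4\,dv\wedge dv'-v'\,dv\wedge d(u_3u_4)-v\,d(u_3u_4)\wedge dv'\bigr).
\]
After integration by parts we obtain the exact identity
\begin{equation}\label{null}
4h^2\int u_3u_4\,dv\wedge dv'=\int\varphi_3\wedge\varphi_4'+\int\varphi_4\wedge\varphi_3' .
\end{equation}

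We evaluate $\int\varphi_3\wedge\varphi_4'$, taking $u_1,u_2$ normalized and omitting negligible errors. By \eqref{standing} and the commutator formula,
\[
*\,d\varphi_3=h(u_3\Delta v-v\Delta u_3)=2i\,u_3\Op(|\xi|\mathcal XB)u_1\quad\text{in }L^\infty .
\]
On $S^*\widetilde M$ we have $\mathcal XB=\int\psi'(t)\,\tilde b_a\circ\Phi_{-t}\,dt$. So $d\varphi_3$ lives on two sets $D_-$ and $D_+$, which correspond to times near $L/4$ and $3L/4$. By flow invariance and \eqref{mw},
\[
\int_{D_\mp}d\varphi_3=\pm F,\qquad F=2i\langle m_au_1,u_3\rangle .
\]
The same holds for $\varphi_4'$, with sets $D'_\mp$ and with $F'=\overline{2i\langle m_{a'}u_2,u_4\rangle}$.

By Lemma~\ref{cross}, $D'_\pm$ do not meet $\Omega$. Thus $\varphi'_4$ is closed on the convex set $\Omega$. Integrating it along geodesics from a fixed point of $\Omega\cap\Omega'$, we write $\varphi_4'=dG$ on $\Omega$. The homotopy formula shows that the error remains negligible within distance $L$ of $o$, which is all that we use. Then
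\[
\int\varphi_3\wedge\varphi_4'=\int G\,d\varphi_3 .
\]
The sets $D_-$ and $D_+$ lie in the two different components of $\Omega\setminus\Omega'$. These components are convex and $\varphi_4'$ vanishes on them, so $G$ is constant on each. The jump of $G$ is the integral of $\varphi_4'$ along a geodesic from one end of $\Omega$ to the other. Such a geodesic separates $D'_-$ from $D'_+$, so by Stokes' theorem the jump is $\pm F'$. Hence $\int\varphi_3\wedge\varphi_4'=\pm FF'$, with a sign that depends only on the crossing pair.

By \eqref{null}, the building block therefore compresses to $\pm(A+A^t)$ on $\HH$, where $A=m_au_1u_2^*m_{a'}$. Write $\rho^{1/2}Y_w\rho^{1/2}$ as a sum of rank one matrices $u_1u_2^*$. Add the corresponding blocks with the right signs, sum over $w$, and take the real part. This defines $V$ and proves \eqref{pot1}.

\emph{Size.} Let $\{e_k\}$ be the real basis of $\HH$, and let $U=(\rho^{1/2}e_k)_k$. This vector-valued function satisfies $|U(x)|^2=\rho(x,x)\le\Lambda$. The contribution of $w$ to $V$ is a bilinear expression in $d\Op(B)U$ and $d\overline{\Op(B')U}$, with coefficient matrix $Y_w$.

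Fix $x$ and a chart around it, in which $\Op(B)$ may be replaced by $B(x,hD)$. A lift of a crossing pair contributes at $x$ only if $x\in\Omega\cap\Omega'\subset B(o,C\e L)$. In that case all the geodesics involved pass through $x$ and within distance one of $z_n$. So $B(x,\cdot)$ and $B'(x,\cdot)$ are supported in one ball of radius $r=e^{-L/2+C\e L}$, with some center $\xi_0$. The first and second derivatives of $\Phi_t$ are $O(e^{(1+\e)|t|})$ and $O(e^{2(1+\e)|t|})$. Hence $|\partial_\xi^\nu B|,|\partial_\xi^\nu B'|\le Cr_1^{-|\nu|}$ for $|\nu|\le2$, where $r_1=e^{-L/2-C\e L}$. By \eqref{overlap}, each $\xi$ lies in at most $e^{C\e L}$ of these supports, as $w$ and its lift vary.

Let $c_k(\xi)$ be any family of symbols with these three properties. For vectors $t_k$, the Cauchy--Schwarz inequality and Plancherel's theorem give
\[
\Bigl\|\sum\check c_kt_k\Bigr\|_{L^1}\le Cr_1^{-1}\Bigl\|(1-r_1^2\Delta_\xi)\sum c_kt_k\Bigr\|_{L^2}\le e^{C\e L}\Bigl(\sum|t_k|^2\Bigr)^{1/2}.
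\]
By duality,
\begin{equation}\label{square}
\sum_k|c_k(hD)U(x)|^2\le e^{C\e L}\Lambda .
\end{equation}
Now, for any functions $v,v'$,
\[
h^2dv\wedge dv'=(hd-i\xi_0)v\wedge h\,dv'+i\xi_0v\wedge(hd+i\xi_0)v' .
\]
Moreover $h\partial$ acts on a product as $h\partial-i\xi_0$ on the first factor plus $h\partial+i\xi_0$ on the second. Each of these shifted derivatives multiplies the symbol $B$ or $B'$ by $i(\xi-\xi_0)=O(r)$, up to a negligible error. So $h^j\partial^jV(x)$ carries $j+1$ factors of $r$. The Cauchy--Schwarz inequality and \eqref{square} now give \eqref{pot2}.
\end{proof}

\section{Proof of Proposition~\ref{excess}}

We shall choose $\e$ and $\ell$, then a small $\theta>0$, then integers $P,Q\ge100$, and finally $\sigma$. None of them will depend on $g\in\mathcal U$. For a large integer $J_Q$ put
\[
J_q=P^{Q-q}J_Q,\quad n_q=110J_q\quad(-1\le q\le Q),\qquad L_*=n_{-1}\ell,\qquad \eta_0=e^{\theta J_0}.
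\]
By Weyl's law there is $\la\in[e^{L_*/\beta},2e^{L_*/\beta}]$ such that at least $c\eta_0$ eigenvalues lie within $\eta_0$ of $\la^2$. Let $K=\la^\sigma$, with $\sigma$ so small that
\begin{equation}\label{K}
\log K\le\theta J_Q/P .
\end{equation}
We assume that
\begin{equation}\label{hyp}
\mm_x(V,1)\le K\quad\text{for all $x$ and all $V$ satisfying \eqref{adm}},
\end{equation}
and we derive a contradiction when $J_Q$ is large. Taking $V=0$ gives $\Pi(x,x)\le CKN$, and in particular \eqref{standing}.

\subsection{Reduction to matrices}

Call a real symmetric matrix $A$ on $\HH$ \emph{realizable} if $\|A-\Pi(-\Delta-\la^2+V)\Pi\|\le1$ for some $V$ that satisfies \eqref{adm} and $\|V\|_\infty\le N^{1/2}$.

\begin{lemma}\label{model}
Let $A$ be realizable, $1\le\eta\le N$, and $\rho=\im(A-i\eta)^{-1}$. Then $\rho(x,x)\le CK$ and $\tr\rho^{2/3}\le CK\eta^{1/3}$.
\end{lemma}

\begin{proof}
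Let $z=t+i$ with $|t|\le N/2$, and let $R=(-\Delta-\la^2-z)^{-1}(1-\Pi)$. Then $\|R\|\le2/N$, and $\|R^*\phi_x\|_2^2\le CK/N$ by \eqref{hyp}. For $\psi\in\HH$ put $\psi'=\psi-RV\psi$. We have
\[
\|(-\Delta+V-\la^2-z)\psi'\|_2\le\|(A-z)\psi\|_2+3\|\psi\|_2,\qquad |\langle\psi',\phi_x\rangle-\psi(x)|\le C\sqrt K\|\psi\|_2 .
\]
By \eqref{hyp}, $\|(-\Delta+V-\la^2-\bar z)^{-1}\phi_x\|_2\le C\sqrt K$. Hence $|\psi(x)|\le C\sqrt K\|(A-z)\psi\|_2$. It follows that $1_I(A)(x,x)\le CK$ for unit intervals $I\subset[-N/2,N/2]$. The rest of the spectrum has mass at most $CKN$ at $x$. Both claims follow by summation.
\end{proof}

Write $t=\tr\rho$ and $\hat\rho=\rho/t$. We say that $(A,\eta)$ is at \emph{stage} $q$, where $0\le q<Q$, if $\theta J_{q+1}<\log\eta\le\theta J_q$. We say that it is \emph{regular} if $A$ is realizable and $t\ge1/K$. Let $S(X)=-\tr X\log X$. Since $S(\hat\rho)\le3\log\tr\hat\rho^{2/3}$, a regular pair at stage $q$ satisfies
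\begin{equation}\label{reg}
\hat\rho(x,x)\le CK^2,\qquad (\tr\hat\rho^{2/3})^3\le CK^5\eta,\qquad S(\hat\rho)\le2\theta J_q .
\end{equation}

\subsection{Entropy}

For nonnegative matrices let $\sD(X\|Y)=\tr(X\log X-X\log Y-X+Y)$. We use these standard facts \cite{OP}:
\begin{itemize}
\item $\sD$ is jointly convex and homogeneous, and it decreases under trace preserving completely positive maps;
\item $S$ is strongly subadditive and satisfies Fannes' continuity estimate;
\item Pinsker's inequality $\|X-Y\|_1^2\le2\sD(X\|Y)$ holds when $\tr X=\tr Y=1$.
\end{itemize}
We also use the inequality $\|X^{1/2}-Y^{1/2}\|_{HS}^2\le\|X-Y\|_1$ of \cite{PS}. Finally, if $C^{-1}Y\le X\le CY$, then operator monotonicity of the logarithm gives
\begin{equation}\label{revpin}
\sD(X\|Y)\le\tr(X-Y)(\log X-\log Y)\le\log C\,\|X-Y\|_1 .
\end{equation}

The matrices $\omega_w=\hat\rho^{1/2}m_w\hat\rho^{1/2}$ define a joint state of random letters $X_k$ and of a quantum system $R$ whose own state is $\hat\rho$. The word $w$ has probability $\mu(w)=\tr\omega_w$. We write $\sH$ for conditional entropy and $\mathsf I$ for mutual information in this state. The information between $R$ and any set of letters lies in $[0,S(\hat\rho)]$. By \eqref{mw} and Fannes' estimate, all entropies are invariant under shifts of the positions, up to errors $O(h^{1/3})$. These errors are harmless, and we omit them.

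For a block of positions, let $\mathcal E\rho=\bigoplus_wm_w^{1/2}\rho\,m_w^{1/2}$, the sum being over the words in that block. Put
\[
\mathcal C(\rho)=S(\mathcal E\rho)-S(\rho)=t\,\sH(\text{word}\,|\,R).
\]
If $\rho'$ is a random matrix with mean $\rho$, then
\begin{equation}\label{increment}
\E\,\mathcal C(\rho')-\mathcal C(\rho)=\E\bigl[\sD(\rho'\|\rho)-\sD(\mathcal E\rho'\|\mathcal E\rho)\bigr]\ge0 .
\end{equation}
Passing to a smaller block can only decrease \eqref{increment}, since $\mathcal E$ for the larger block factors through $\mathcal E$ for the smaller one. We write $\mathcal C_q$ for the block $[-105J_q,5J_q)$, which has length $n_q$.

\subsection{Crossing pairs are abundant}

\begin{lemma}\label{branch}
Let $\ell$ be large and $\theta$ small, and let $(A,\eta)$ be regular at stage $q$. Write $J=J_q$. There are $0\le i<100J$ and $J\le j<2J$, and a set $\mathcal B$ of words in the positions $[-i,j]$, with $\mu(\mathcal B)\ge1/100$, such that the following holds. Over each $w\in\mathcal B$ there is a crossing pair $\{a,a'\}$ with
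\begin{equation}\label{similar}
\|\omega_b-\pi_b\,\omega_w\|_1\le\theta^{1/4}\mu(w),\qquad b=a,a',
\end{equation}
for some numbers $\pi_b\ge c_1$. Here $c_1>0$ depends only on $\ell$.
\end{lemma}

\begin{proof}
By Lemma~\ref{frost}, \eqref{K} and \eqref{reg},
\begin{equation}\label{small}
\mu(w)\le e^{-n\ell/3}\quad\text{for words of length }n,\quad J\le n\le n_{-1}.
\end{equation}
Consider the conditional law $\nu$ of a letter that extends a given word on one side. Call it \emph{spread} if two letters of probability at least $\sa^{-2}$ add points of $\mathcal Z$ that are at least $C_0$ apart. Otherwise the number of letters of probability at least $\sa^{-2}$ is bounded independently of $\ell$, and so, for large $\ell$,
\begin{equation}\label{nonspread}
\sH(\nu)\le2\log\sum\nu^{1/2}\le\ell/100 .
\end{equation}
In all cases $2\log\sum\nu^{1/2}\le\log\sa\le1.01\ell$. Put $I=100J$, and fix $j\in[J,2J)$.

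Let $\mathcal F$ be the event that the law of $X_{j+1}$, given $X_{[-I,j]}$, is spread. By stationarity, the entropy of a letter given the $n$ preceding ones decreases in $n$. Apply \eqref{small} to words of length $100(I+j+1)$. This gives $\sH(X_{j+1}|X_{[-I,j]})\ge0.3\ell$, and then \eqref{nonspread} gives $\mu(\mathcal F)\ge1/4$.

Let $w_i=X_{[-i,j]}$. Let $\mathcal P_i$ be the event that the law $\nu_i$ of $X_{-i-1}$, given $w_i$, is spread, and let $s$ be the number of $i<I$ for which it occurs. The product over $0\le i<I$ of the ratios $\nu_i(X_{-i-1})^{-1/2}/\sum\nu_i^{1/2}$ has mean one. By Markov's inequality, with probability at least $0.99$,
\[
\log\bigl(\mu(w_0)/\mu(w_I)\bigr)\le2\log100+1.01\,s\ell+I\ell/100 .
\]
Also $\mu(w_0)\ge\sa^{-2J}/100$ with probability at least $0.99$. Together with \eqref{small}, this shows that $s\ge I/4$ with probability at least $0.98$. Hence the average of $\mu(\mathcal F\cap\mathcal P_i)$ over $i$ is at least $1/20$.

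Now write $w=X_{[-i,j]}$, $p=X_{-i-1}$ and $f=X_{j+1}$. Then
\[
\kappa(i,j):=\sum_{p,w,f}\sD\bigl(\omega_{pwf}\,\|\,\mu(p|w)\mu(f|w)\omega_w\bigr)=\mathsf I(p;f|w)+\mathsf I(p;R|w)+\mathsf I(f;R|pw).
\]
By the chain rule, the sums over $i$ of the first two terms are at most $\log\sa$ and $S(\hat\rho)$, and the sum over $j$ of the third is at most $S(\hat\rho)$. By \eqref{reg}, the average of $\kappa$ is at most $3\theta$. We can therefore fix $(i,j)$ with $\mu(\mathcal F\cap\mathcal P_i)\ge1/40$ and $\kappa\le120\theta$.

Let $\mathcal B$ be the set of $w$ for which $\mathcal P_i$ holds, $\mu(\mathcal F|w)\ge1/100$, and
\[
\sum_{p,f}\|\omega_{pwf}-\mu(p|w)\mu(f|w)\omega_w\|_1\le\theta^{1/4}\mu(w).
\]
The first two conditions hold on a set of measure at least $1/40-1/100$. By Pinsker's inequality, the third fails on a set of measure $O(\theta^{1/4})$. So $\mu(\mathcal B)\ge1/100$.

Let $w\in\mathcal B$. By $\mathcal P_i$, there are letters $p,p'$ of conditional probability at least $\sa^{-2}$ whose new points are $C_0$ apart. By pigeonholing over the pairs of letters that witness $\mathcal F$, there are such letters $f,f'$ of conditional probability at least $\sa^{-4}/100$. Lemma~\ref{cross} provides the crossing pair, and we may take $c_1=\sa^{-6}/100$.
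\end{proof}

\subsection{One step of the martingale}

Let $T$ be real symmetric with $\|T\|\le\frac12$, and put $T_\pm=\frac12(1\pm T)$. Let $s_\pm$ be independent standard Cauchy variables. The \emph{step with $T$} replaces $(A,\eta)$ by
\begin{equation}\label{step}
A'=A-\tfrac34\eta\,(s_+T_++s_-T_-),\qquad \eta'=\eta/4 .
\end{equation}
The function
\begin{equation}\label{herglotz}
\mathcal G(\zeta_+,\zeta_-)=(A-\zeta_+T_+-\zeta_-T_--i\eta/4)^{-1}
\end{equation}
is bounded and holomorphic for $\im\zeta_\pm\ge0$. It equals $(A-i\eta)^{-1}$ at $\zeta_\pm=\frac34i\eta$. So the Poisson formula gives $\E\rho'=\rho$, where $\rho'=\im(A'-i\eta')^{-1}$. With $t'=\tr\rho'$, define
\[
\operatorname{gain}=t^{-1}\,\E\bigl[t'\log(t'/t)\bigr],\qquad \operatorname{loss}_q=t^{-1}\bigl(\E\,\mathcal C_q(\rho')-\mathcal C_q(\rho)\bigr).
\]
Both are nonnegative. We say that $T$ is \emph{available at stage $q$} if there is a smooth real $V$ with
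\[
\|\Pi V\Pi-T\|\le h^{1/2},\qquad\|V\|_\infty\le e^{L_*},\qquad \|V\|_{C^j}\le\la^je^{-J_q}\quad(j=2,3).
\]

\begin{lemma}\label{key}
One can choose $\theta>0$ and $c_*>0$, depending only on $\ell$, so that the following holds for large $\la$. If $(A,\eta)$ is regular at stage $q$, then there is an available $T$ whose step satisfies $\operatorname{gain}+\operatorname{loss}_q>c_*$.
\end{lemma}

\begin{proof}
Take $\mathcal B$ from Lemma~\ref{branch}. We may assume that the step with $T=0$ has $\operatorname{loss}_q\le c_0$, for a small absolute constant $c_0$.

\emph{The words detect a change of energy.} For $T=0$, the step only moves the spectral parameter. It is the composition of two martingale steps, the first of which replaces $i\eta$ by $z=\eta(s+i/2)$, with $s$ Cauchy of scale $1/2$. This first step replaces $\rho$ by $r_s(A/\eta)\rho$, where
\[
r_s(y)=\frac{(y^2+1)/2}{(y-s)^2+1/4}.
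\]
Let $\Psi(r)=r\log r-r+1$ and $\hat\rho_s=r_s(A/\eta)\hat\rho$. For the words in the positions $[-i,j]$, let
\[
\sD_w(s)=\sD\bigl(m_w^{1/2}\hat\rho_sm_w^{1/2}\,\|\,m_w^{1/2}\hat\rho\,m_w^{1/2}\bigr).
\]
By \eqref{increment} and the remark after it,
\[
\E_s\sum_w\Bigl[\tr\bigl(m_w\hat\rho\,\Psi(r_s(A/\eta))\bigr)-\sD_w(s)\Bigr]\le c_0 .
\]
Each bracket is nonnegative, as one sees by splitting $\hat\rho$ into its spectral pieces and using the joint convexity of $\sD$. We may therefore restrict to $w\in\mathcal B$ and $|s|\le1$.

In that range $C^{-1}\le r_s\le C$, and $\int_{-1}^1\Psi(r_s(y))\,ds\ge c$ uniformly in $y\in\mathbb R$. Recall that $\mu(\mathcal B)\ge1/100$. If $c_0$ is small, \eqref{revpin} gives an $s\in[-1,1]$ such that $X=\hat\rho_s-\hat\rho$ satisfies $\sum_{\mathcal B}\|m_w^{1/2}Xm_w^{1/2}\|_1\ge c_2$, with $c_2>0$ absolute. Write $X=\hat\rho^{1/2}Z\hat\rho^{1/2}$, so that $\|Z\|\le C$. By polar decomposition, the last inequality reads
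\begin{equation}\label{visible}
\sum_{w\in\mathcal B}\|\omega_w^{1/2}Z\omega_w^{1/2}\|_1\ge c_2 .
\end{equation}

\emph{Construction of $T$.} Let $n=i+j+1$ and $L=n\ell\ge J_q\ell$. For $b=a,a'$, let $\tilde\omega_b$ be $\omega_b$ with its eigenvalues below $\tau$ replaced by zero. There are at most $\sa^{n+2}$ words $b$, and $\sum\omega_b\le\hat\rho$. By the concavity of $\tr(\cdot)^{2/3}$,
\[
\sum_b\|\omega_b-\tilde\omega_b\|_1\le\tau^{1/3}\sum_b\tr\omega_b^{2/3}\le(\tau\,\sa^{n+2})^{1/3}\tr\hat\rho^{2/3}.
\]
By \eqref{reg}, this is at most $\theta$ when $\tau^{-1}=C\theta^{-3}\sa^{n+2}K^5\eta$. Combining \eqref{similar}, \eqref{visible} and the inequality of \cite{PS}, we get
\[
\sum_{w\in\mathcal B}\|\tilde\omega_{a'}^{1/2}Z\tilde\omega_a^{1/2}\|_1\ge c_1c_2-C\theta^{1/8}\ge c_1c_2/2 ,
\]
where we have now fixed $\theta$.

Choose unitary matrices $U_w$ such that $\tr(\tilde\omega_{a'}^{1/2}Z\tilde\omega_a^{1/2}U_w)$ equals the corresponding trace norm. Put $Y_w=\tilde\omega_a^{-1/2}U_w\tilde\omega_{a'}^{-1/2}$, with the inverses taken on the ranges. Let $T_0$ be as in Proposition~\ref{pot}, with $\hat\rho$ in place of $\rho$. Then $\tr(XT_0)\ge c_1c_2/2$.

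Each $m_a^{1/2}\hat\rho^{1/2}Y_w\hat\rho^{1/2}m_{a'}^{1/2}$ is a contraction, and $\sum m_a\le1$, $\sum m_{a'}\le1$. So $\|T_0\|\le1$ by the Cauchy--Schwarz inequality. Since $X$ is real symmetric, $T=\frac14\re(T_0+T_0^{\,t})$ satisfies
\[
\|T\|\le\tfrac12,\qquad \tr(XT)\ge c_1c_2/4 .
\]
By Proposition~\ref{pot} and \eqref{reg}, $T$ is given, up to negligible errors, by a potential with
\[
h^j\|V\|_{C^j}\le CK^7\eta\,e^{L-(j+1)L/2+C\e L},\qquad j\le3 .
\]
We fix $\e$ so that $C\e\le1/8$ here. Since $K^7\eta\le e^{2\theta J_q}$, the right side is at most $e^{L}$ for $j=0$, and at most $e^{-L/4}$ for $j=2,3$. Thus $T$ is available.

\emph{The gain.} Let $G(z)=(A-z)^{-1}$. We have $tX=\im\int G(z)^2\,dz$, integrated along the segment from $i\eta$ to $\eta(s+i/2)$. So $\eta\,|\tr(TG(z)^2)|\ge ct$ at some point $z$ of this segment, with $c$ depending only on $\ell$. On the other hand,
\[
\tr(TG(z)^2)=(\partial_{\zeta_+}-\partial_{\zeta_-})\tr\mathcal G\quad\text{at }\zeta_\pm=z-i\eta/4 .
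\]
The function $\im\tr\mathcal G-t$ is the double Poisson integral of its boundary values $t'-t$. At the point $z-i\eta/4$, the gradient of the Poisson kernel is at most $C/\eta$ times the Poisson kernel at $\frac34i\eta$. Hence $\E|t'-t|\ge ct$. Pinsker's inequality now gives $\operatorname{gain}\ge c^2/2$.
\end{proof}

\subsection{End of the proof}

Start from $A_0=(-\Delta-\la^2)|_\HH$ and $\eta_0$. By the choice of $\la$, we have $t_0\ge c$. Make successive steps \eqref{step}, so that $\eta_k=4^{-k}\eta_0$, until all the stages $0,\dots,Q-1$ have been passed. Say that a step \emph{fails} if $\max|s_\pm|>K^2$.

If no step has yet failed and $t_k\ge1/K$, we use the matrix $T$ of Lemma~\ref{key}. Otherwise we use $T=0$. The choice can be made measurably, by taking the first suitable $T$ in a countable dense set of available matrices.

Before the first failure, $A_k$ is realizable. Indeed there are $O(\log\la)$ steps, and a step at stage $q$ adds a constant and a multiple of an available matrix, both with coefficients at most $\eta_kK^2\le e^{2\theta J_q}$. The bounds \eqref{adm} and $\|V\|_\infty\le N^{1/2}$ for the total potential then follow from \eqref{K}.

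The $\rho_k$ form a martingale. Denote the final values by $\rho_*$ and $t_*$, and let $\Q$ be the probability measure with density $t_*/t_0$. Under $\Q$, the $\hat\rho_k$ form a martingale.

We first show that irregular pairs are rare under $\Q$. Clearly $\Q(t_k<1/K)\le C/K$. Next consider a step from a realizable $A$. On $|s|>K^2$, the Poisson kernel at height one is at most $CK^{-2}$ times the kernel at height $K^2$. Hence
\[
\E\bigl[t';\ |s_+|>K^2\bigr]\le CK^{-2}\,\tr\im\mathcal G(\tfrac34iK^2\eta,\tfrac34i\eta).
\]
The last resolvent has the form $(A-iB)^{-1}$ with $cK^2\eta\le B\le CK^2\eta$, because $T_+\ge\frac14$. By the resolvent identity, its imaginary part is at most $C\im(A-iK^2\eta)^{-1}$. This has trace at most $CK$ by Lemma~\ref{model}. The same argument applies to $s_-$. Summing over the steps, we find that
\begin{equation}\label{rare}
\Q(\text{some step fails or some pair is irregular})\le CK^{-1}\log\la .
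\end{equation}
In all cases $\log t_*$ and $S(\hat\rho_k)$ are at most $C\log\la$. So the event \eqref{rare} contributes $o(1)$ to the upper bounds for their expectations.

The gains telescope, and Lemma~\ref{model} gives
\begin{equation}\label{gains}
\sum_k\E_\Q\operatorname{gain}=\E_\Q\log(t_*/t_0)\le\log K+C .
\end{equation}

To bound the losses, let $\sH_n(\hat\rho)$ be the Shannon entropy of a word of length $n$. It is concave in $\hat\rho$. Put
\[
y_q=n_q^{-1}\,\E_\Q\sH_{n_q}(\hat\rho_*)\in[0,\log\sa].
\]
By telescoping, there is a $q\in[0,Q)$ with $y_q-y_{q-1}\le Q^{-1}\log\sa$. Let $k_q$ be the first step of stage $q$. Conditioning decreases entropy, so $\E_\Q\mathcal C_q(\hat\rho_*)\le n_qy_q$. A word of length $n_{q-1}$ consists of $P$ words of length $n_q$. So strong subadditivity, stationarity, the concavity of $\sH_n$ and \eqref{reg} give
\[
\E_\Q\mathcal C_q(\hat\rho_{k_q})\ge\frac1P\,\E_\Q\bigl[\sH_{n_{q-1}}(\hat\rho_{k_q})-S(\hat\rho_{k_q})\bigr]\ge n_qy_{q-1}-\frac{2\theta J_q}P-o(1).
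\]
The losses telescope as well, and therefore
\begin{equation}\label{losses}
\sum_{k\ge k_q}\E_\Q\operatorname{loss}_q\le\frac{110J_q\log\sa}Q+\frac{2\theta J_q}P+o(1).
\end{equation}

Stage $q$ has at least $\theta J_q/2$ steps. By Lemma~\ref{key} and \eqref{rare}, each of them contributes at least $c_*/2$ to the sum of \eqref{gains} and \eqref{losses}. Using \eqref{K}, we conclude that
\[
\frac{c_*\theta}4\le\frac{110\log\sa}Q+\frac{3\theta}P+o(1).
\]
Since $c_*$ and $\theta$ do not depend on $P$ and $Q$, this is false when $P$ and $Q$ are chosen large. Hence \eqref{hyp} fails for all large $J_Q$. This proves Proposition~\ref{excess}, and with it Theorem~\ref{main}. \qed

\begin{thebibliography}{STZ}

\bibitem[AF]{AF} R. Alicki and M. Fannes, \emph{Defining quantum dynamical entropy}, Lett. Math. Phys. 32 (1994).

\bibitem[An]{An} N. Anantharaman, \emph{Entropy and the localization of eigenfunctions}, Ann. of Math. 168 (2008).

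\bibitem[AN]{AN} N. Anantharaman and S. Nonnenmacher, \emph{Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier 57 (2007).

\bibitem[Be]{Be} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977).

\bibitem[Bo]{Bo} J. Bourgain, \emph{Eigenfunction bounds for compact manifolds with integrable geodesic flows}, IH\'ES preprint (1993).

\bibitem[CG]{CG} Y. Canzani and J. Galkowski, \emph{Eigenfunction concentration via geodesic beams}, J. Reine Angew. Math. 775 (2021).

\bibitem[Do]{Do} H. Donnelly, \emph{Exceptional sequences of eigenfunctions for hyperbolic manifolds}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem[GS]{GS} S. Ganguly and N. Srivastava, \emph{On non-localization of eigenvectors of high girth graphs}, Int. Math. Res. Not. (2021).

\bibitem[Ho]{Ho} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968).

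\bibitem[IV]{IV} M. Ingremeau and M. Vogel, \emph{Improved $L^\infty$ bounds for eigenfunctions under random perturbations in negative curvature}, arXiv:2403.13739.

\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem[Ll]{Ll} P. Lloyd, \emph{Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian}, J. Phys. C 2 (1969).

\bibitem[Mi]{Mi} D. Mili\'cevi\'c, \emph{Large values of eigenfunctions on arithmetic hyperbolic surfaces}, Duke Math. J. 155 (2010).

\bibitem[OP]{OP} M. Ohya and D. Petz, \emph{Quantum entropy and its use}, Springer, 1993.

\bibitem[PS]{PS} R. Powers and E. St\o rmer, \emph{Free states of the canonical anticommutation relations}, Comm. Math. Phys. 16 (1970).

\bibitem[RS]{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

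\bibitem[Sa]{Sa} P. Sarnak, \emph{Arithmetic quantum chaos}, The Schur lectures (1992), Israel Math. Conf. Proc. 8 (1995).

\bibitem[Sm]{Sm} H. Smith, \emph{Spectral cluster estimates for $C^{1,1}$ coefficients}, Amer. J. Math. 128 (2006).

\bibitem[STZ]{STZ} C. Sogge, J. Toth and S. Zelditch, \emph{About the blowup of quasimodes on Riemannian manifolds}, J. Geom. Anal. 21 (2011).

\bibitem[SZ1]{SZ1} C. Sogge and S. Zelditch, \emph{Riemannian manifolds with maximal eigenfunction growth}, Duke Math. J. 114 (2002).

\bibitem[SZ2]{SZ2} C. Sogge and S. Zelditch, \emph{Focal points and sup-norms of eigenfunctions}, Rev. Mat. Iberoam. 32 (2016).

\bibitem[Ta]{Ta} L. Tartar, \emph{Compensated compactness and applications to partial differential equations}, Heriot-Watt Symposium IV, Pitman, 1979.

\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

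\end{document}
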